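\documentclass[aps,pra,notitlepage,nofootinbib,11pt]{revtex4-1}
\usepackage{amsmath,amsthm,amsfonts,amssymb,braket}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\usepackage[capitalize,nameinlink]{cleveref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\acc}{\mathsf{acc}}
\newcommand{\wall}{\mathsf{wall}}

\begin{document}
\title{Separating Bounded Dependence from Distributed Quantum Computation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how far the bounded-dependence model, the standard tool for proving lower bounds on
distributed quantum algorithms, can be from the quantum-LOCAL model.
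We construct a locally checkable labeling problem that has an error-free bounded-dependence
solution of polylogarithmic locality on every $n$-node input,
but whose round complexity is $\Theta(\sqrt n)$ for deterministic, randomized, and quantum algorithms alike.
The gap is the largest possible up to polylogarithmic factors,
since it matches the classical simulation of Balliu et al.
We also show that a $T$-round quantum algorithm for this problem has worst-case success probability
$\exp(-\Omega(n/T^2))$.
\end{abstract}

\maketitle

\section{Introduction}

A distributed algorithm is, informally, a way for the nodes of a graph to solve a problem about
that graph by talking to their neighbors, and its cost is the number of rounds of conversation~\cite{Linial}.
The best understood problems are the locally checkable labelings (LCLs)~\cite{NS},
for which degrees and alphabets are bounded and a solution can be verified within a constant radius.
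When the nodes are quantum computers that exchange qubits, one obtains the quantum-LOCAL model~\cite{GKM}.
Its power for LCLs is still poorly understood.

Most lower bounds in this model make no use of quantum mechanics.
They use two properties of the output of a $T$-round algorithm:
its law on a set of nodes depends only on the input within distance $T$ of that set,
and its restrictions to distant sets are independent.
Allowing every family of distributions with these two properties gives the
bounded-dependence model~\cite{Akbari}, which extends the finitely dependent processes
of probability theory~\cite{HL}.
For some problems, such as approximate coloring, arguments of this type are nearly tight~\cite{ApproxCol}.
One would like to know how much they can lose in general.

It was shown in Ref.~\cite{Balliu} that the loss is limited: an LCL with bounded-dependence locality $T$
can be solved classically in $O(\sqrt{nT}\polylog n)$ rounds.
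That work observes that the square root is necessary for a stronger model, component-wise online-LOCAL.
A gap of $\log n$ against $\sqrt n$ is also known when shared randomness is allowed~\cite{Shared},
but shared randomness violates the independence property.
For bounded dependence itself, the gaps that we know of in the literature are much smaller.
Against classical algorithms, they are $O(1)$ against $\Omega(\log^* n)$ for symmetry breaking~\cite{HL,Akbari},
and $O(\log n)$ against $\Omega(\log n\log^{0.99}\log n)$~\cite{Balliu}.
Against quantum algorithms, separations were found recently for coloring cycles,
when the algorithm is anonymous and never errs~\cite{ProbOne}
or uses a single round of one-way communication~\cite{GurLi}.

In this paper we show that the square root is the true answer.
We construct an LCL $\Pi$, defined on all labeled graphs of degree at most four, such that
\emph{$\Pi$ has bounded-dependence locality $\polylog n$, while its complexity is $\Theta(\sqrt n)$
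in the deterministic, randomized, and quantum-LOCAL models.}
The lower bound holds for algorithms that use identifiers, know $n$, and need only succeed with
some constant probability.
Thus the simulation of Ref.~\cite{Balliu} is tight at polylogarithmic locality,
and it remains tight if the simulating algorithm is allowed to be quantum.
We do not know whether the same gap can be reached with constant locality.

The problem asks for a set of edges that meets every node of a grid an odd number of times.
This is the Gauss law of the ``odd'' $\ZZ_2$ gauge theory~\cite{MSF}, with one charge on every site.
On the plane, one solution is a perfect matching by horizontal edges.
Choosing it requires knowing which columns are even,
but the choice is forgotten once we add the boundary of each face independently with probability $1/2$.
The resulting distribution has bounded dependence.
On a torus with an odd number of sites there is no solution at all,
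although the torus looks everywhere like the plane.
We turn this into a quantum lower bound by showing that a short-range entangled state which satisfies
the Gauss law approximately, on large cells, determines an exact solution on those cells.
The argument belongs to the family of Lieb-Schultz-Mattis theorems for higher-form symmetries~\cite{KSKR}.
It borrows the truncation of symmetry operators~\cite{ElseNayak} and the algebra of hopping
operators~\cite{LevinWen}, which have been used to prove long-range entanglement in related settings~\cite{HKP}.

These two statements may appear to be incompatible, since an LCL carries no promise and an odd torus
is a legal input.
The main work is to reconcile them.
We label the rows and columns of the grid by a sequence in which a window of length $O(\log^2 n)$
determines its position modulo an odd number larger than $n$.
Wherever the labels depart from this sequence, the output may exhibit a proof of that fact,
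and the nodes holding the proof are excused from the parity constraint.
Away from such places an $n$-node graph is too small to contain a cycle that winds around a torus,
so the planar distribution can be used.
On the other hand, there is an odd torus of exponential size in which no window of side $\sqrt n$
contains such a proof.
A quantum algorithm is a program, and can be run on this torus although the torus has far more than $n$ nodes.
A bounded-dependence outcome is only a list of distributions for $n$-node graphs, and cannot.
The devices of checking a grid locally and of writing a computation on it are standard~\cite{NS,Grids,Shared},
and our sequence is of Toeplitz type~\cite{JK}.

The paper is organized as follows.
In \cref{sec:problem} we review the models, construct the sequence, and define $\Pi$.
In \cref{sec:clean} we show that an arbitrary input has consistent planar coordinates away from the
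excused nodes, and that parity errors near those nodes can be repaired locally.
In \cref{sec:strings} we prove the statement about short-range entangled states;
this section can be read independently.
The pieces are assembled in \cref{sec:main}.
The main results are \cref{thm:bd} and \cref{thm:quantum}, for bounded dependence and for quantum algorithms
respectively, and they are combined in \cref{cor:main}.

We write $\polylog n$ for a quantity bounded by $O(\log^c n)$ with an absolute constant $c$,
and $e_1,e_2$ for the standard basis of $\ZZ^2$.

\section{Odd Subgraph Problem and Its Exemptions}
\label{sec:problem}

\subsection{Review of Distributed Models}
\label{sec:models}

An input is a simple graph $G$ with $n$ nodes and degree at most four.
Its nodes and half-edges%
\footnote{A half-edge is a pair consisting of a node and an edge incident to it.}
carry labels from finite sets, and its nodes have distinct identifiers in $\{1,\ldots,n^c\}$
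for a fixed $c\ge1$.
Every node knows $n$.
An LCL asks for a second labeling, again from finite sets, that satisfies a condition on each
neighborhood of some constant radius.

In the {\bf LOCAL} model all nodes run the same program.
In each round, they compute and then exchange messages of arbitrary size with their neighbors.
In the randomized version they have private random bits.
In {\bf quantum-LOCAL} the computation and the messages are quantum and the outputs are classical.
As usual, the nodes start without shared entanglement or shared randomness.
Each of these three models contains the previous one.

We will use the following description of a $T$-round quantum algorithm.
Purify all randomness and intermediate measurements, and pull the final measurements back through the $T$ rounds.
We obtain a Hilbert space $\bigotimes_v\HH_v$, a product unit vector $\Omega$, and commuting projective
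measurements, one for each node, whose joint outcome on $\Omega$ is the output.
The measurement of $v$ acts only on the factors within distance $T$ of $v$.
The spaces $\HH_v$ may be any separable Hilbert spaces.

An {\bf outcome} assigns to each input a probability distribution on outputs.
It has {\bf bounded dependence with locality $T=T(n)$}~\cite{Akbari} if:
\begin{enumerate}
\item[(i)] whenever sets of nodes $A$ and $A'$ in two $n$-node inputs have isomorphic radius-$T$ views,
including labels and identifiers, the outputs on $A$ and on $A'$ have the same law;
\item[(ii)] in any input, the outputs on two sets with disjoint radius-$T$ neighborhoods are independent.
\end{enumerate}
The output of a $T$-round quantum algorithm has both properties.

\subsection{Address Sequence}

Let $\Sigma=\{0,1,2,*\}$.
Every integer $i\ge1$ is uniquely of the form $i=3^j(3u+d)$ with $j,u\ge0$ and $d\in\{1,2\}$.
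Define
\begin{align}
\omega(i)=\begin{cases}
\text{the ternary digit of $i$ in position $(u \bmod 3^j)$} & \text{if } d=1,\\
* & \text{if } d=2,
\end{cases}
\end{align}
where the digit in position $k$ is the coefficient of $3^k$. For $j\ge0$ put
\begin{align}
\ell_j=9^{j+1},\qquad m_j=3^{3^j}.
\end{align}

\begin{lemma}[Short windows determine long addresses]\label{lem:decode}
There are maps $\phi_j:\Sigma^{\ell_j}\to\ZZ/m_j$, computed by a single polynomial time algorithm,
such that $\phi_j\big(\omega(i)\cdots\omega(i+\ell_j-1)\big)=i \bmod m_j$ for all $i\ge1$.
\end{lemma}
\begin{proof}
We first find $i \bmod 3^{2j+1}$, one digit at a time.
Suppose that $i\bmod 3^t$ is known, where $0\le t\le 2j$.
Since $\ell_j\ge 3^{t+2}$, we can locate nine consecutive multiples $3^tx$ of $3^t$ in the window.
Divide them into three classes according to $x \bmod 3$; we know this partition, but not yet the residues.
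At the class $x\equiv2$ all three letters are $*$.
At the class $x\equiv1$ none is.
The class $x\equiv0$ consists of three consecutive multiples of $3^{t+1}$,
and the one of the form $3^{t+1}(3u+1)$ carries a digit.
Hence the class $x\equiv2$ can be recognized, which gives $i\bmod 3^{t+1}$.

Now we can locate in the window an interval $[B,B+3^{2j+1})$ with $B$ divisible by $3^{2j+1}$.
For $0\le k<3^j$ it contains the position $i_k=B+3^j(3k+1)$.
This position has $d=1$ and $u=B/3^{j+1}+k\equiv k \pmod{3^j}$,
so $\omega(i_k)$ is the digit of $i_k$ in position $k$.
For $k>2j$ this is also the digit of $B$, and for $k\le 2j$ the digit of $B$ is zero.
We thus know $B\bmod m_j$, and since $B-i$ is known we know $i\bmod m_j$.
On a word for which any step fails, let $\phi_j$ be zero.
\end{proof}

A word $y_0\cdots y_{\ell_j}$ is {\bf forbidden} if
$\phi_j(y_1\cdots y_{\ell_j})\ne\phi_j(y_0\cdots y_{\ell_j-1})+1$.
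Words whose length is not of the form $\ell_j+1$ are not forbidden.
By \cref{lem:decode}, no subword%
\footnote{A subword always consists of consecutive letters.}
of $\omega$ is forbidden.

\begin{lemma}[Approximations of odd period]\label{lem:periodic}
Let $w\ge1$ and $M=3^w$, and let $\bar\omega:\ZZ\to\Sigma$ be the $M$-periodic sequence that agrees
with $\omega$ on $\{1,\ldots,M\}$.
Then $\bar\omega$ has no forbidden subword of length at most $w$.
\end{lemma}
\begin{proof}
Let $i=3^j(3u+d)\le w$. Then $2j+1\le3^j\le w$, so $3^{2j+1}$ divides $M$.
Adding $M$ to $i$ therefore changes none of $j$, $d$, and $u\bmod 3^j$.
It also leaves the digits in positions below $w$ unchanged, so $\omega(M+i)=\omega(i)$.
Thus $\bar\omega$ and $\omega$ agree on $\{1,\ldots,M+w\}$,
and every subword of $\bar\omega$ of length at most $w$ is a subword of $\omega$.
\end{proof}

Forbidden words can be recognized in polynomial time, and we fix a cellular automaton that does so.
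It has a finite state set $\Gamma$ containing $\Sigma$ and two further symbols $\sqcup$ and $\acc$.
It acts on a finite row of cells by a rule $\delta$ that updates each cell from its own state and the
states of its two neighbors, a missing neighbor being read as $\wall$.
There is an increasing polynomial $t$ with integer coefficients and $t(\ell)>\ell$ such that,
if the row initially consists of a word $y\in\Sigma^*$ followed by any number of symbols $\sqcup$, then:
\begin{enumerate}
\item[(a)] if the leftmost cell is ever in the state $\acc$, then $y$ is forbidden;
\item[(b)] if $y$ is forbidden and the row has length $t(|y|)$, then the leftmost cell is in the state $\acc$
after $t(|y|)-1$ steps.
\end{enumerate}
Such an automaton is obtained by simulating a one-tape Turing machine that starts at the left end,
rejects if it runs into the right wall, and accepts by returning to the left end and staying there.

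Put $P_j=t(\ell_j+1)$.
Since $P_j$ grows exponentially in $j$ and $m_j$ grows doubly exponentially, we can fix $j_0\ge0$ such that
\begin{align}\label{eq:j0}
P_j\le m_{j-1}\qquad\text{for all } j>j_0 .
\end{align}
Let $h=P_{j_0}$. This is an absolute constant, and $h>2$.

\subsection{Definition of the Problem}

In an input of $\Pi$, every half-edge carries a direction $d\in\{\pm e_1,\pm e_2\}$
and every node $v$ carries two letters $a_1(v),a_2(v)\in\Sigma$.
The labels are arbitrary.
If $v$ has exactly one half-edge with direction $d$, we write $v+d$ for the other end of that edge.

A {\bf chart} is a map $g$ from a rectangle in $\ZZ^2$ to the nodes of $G$ with two properties.
First, whenever $z$ and $z+d$ lie in the rectangle, $g(z)$ and $g(z+d)$ are joined by an edge
labeled $d$ at $g(z)$ and $-d$ at $g(z+d)$.
Second, $a_i(g(z))$ depends only on $z_i$, for $i=1,2$.
A node $v$ is {\bf regular} if there is an injective chart $g$ on $[-h,h]^2$ with $g(0)=v$.
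Regularity can be checked within a constant radius.

Since degrees are at most four, a regular node $v$ and its neighbors all have exactly one half-edge in each direction.
Moreover $(v+d)+d'=(v+d')+d$, $(v+d)+(-d)=v$, and $a_i(v\pm e_{3-i})=a_i(v)$.
Suppose that all nodes within distance $2k$ of $v$ are regular,
and define $v+z$ for $z\in[-k,k]^2$ by taking the horizontal steps first.
These relations show, by induction on $|z_2|$, that $z\mapsto v+z$ is a chart.
It need not be injective.

\begin{definition}[The problem $\Pi$]\label{def:pi}
The output gives each half-edge a bit.
Each node is either {\bf blank}, or has a type $i\in\{1,2\}$, a state in $\Gamma$,
and a subset of the four flags \emph{left, right, bottom, top}.
For a node of type $i$, the direction $e_i$ is called right and $e_{3-i}$ is called up.
The constraints are as follows.
\begin{enumerate}
\item[(C1)] A non-blank node is regular. On each side for which it has no flag, its neighbor is non-blank,
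has the same type, and does not have the opposite flag; the two nodes are then {\bf linked}.
Nodes linked left to right have the same bottom and top flags,
and nodes linked bottom to top have the same left and right flags.
\item[(C2)] A node $v$ of type $i$ with the bottom flag has state $a_i(v)$ or $\sqcup$.
In the latter case the node linked to its right, if any, also has state $\sqcup$.
The state of a non-blank node without the bottom flag is obtained by applying $\delta$ to the node linked below it
and to the left and right linked neighbors of that node.
A node with both the top and left flags has state $\acc$.
\item[(C3)] The two halves of every edge have the same bit. Let $F$ be the set of edges with bit $1$.
Every regular blank node is incident to an odd number of edges of $F$.
\end{enumerate}
\end{definition}

All constraints have constant radius, so $\Pi$ is an LCL.
Constraints (C1) and (C2) say that the non-blank nodes hold an accepting computation.

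A {\bf witness} of level $j$ and type $i$ is an injective chart $g$ on $[0,P_j-1]^2$, all of whose nodes are regular,
such that the word $a_i(g(0))\,a_i(g(e_i))\cdots a_i(g(\ell_je_i))$ is forbidden.
By property (b), we satisfy (C1) and (C2) by writing the computation on this word into the witness,
with flags along its sides.
This can be done simultaneously for any family of pairwise disjoint witnesses.

We need a converse only for the graphs used in the lower bound.
For $w\ge3$, a {\bf block} is a $w\times w$ square of the grid $\ZZ^2$, with its natural directions
and with letters $a_i(z)=\bar\omega(z_i)$, where $\bar\omega$ is as in \cref{lem:periodic}.

\begin{lemma}[Blocks admit no exemptions]\label{lem:sound}
Suppose that $G$ consists of disjoint blocks, some further nodes of degree at most two,
and further edges that meet the blocks only at their corners.
Then every node is blank in every valid output.
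\end{lemma}
\begin{proof}
A regular node and its neighbors have degree four, so every regular node is in the interior of a block.
Suppose that some node is non-blank.
Follow links down and then left to reach a node with the bottom and left flags,
and then follow links right until the right flag appears.
This gives a row of fewer than $w$ nodes inside one block, all with the bottom flag.
If a linked row does not have the top flag, then by (C1) the nodes above it form a linked row of the same length.
The block is finite, so repeating this we reach a row with the top flag.
By (C2) these rows form a computation whose leftmost cell reaches $\acc$,
and whose input word is a subword of $\bar\omega$ of length less than $w$.
This word is forbidden by property (a), contradicting \cref{lem:periodic}.
\end{proof}

\section{Coordinates on Clean Regions}
\label{sec:clean}

In this section $G$ is an arbitrary input with $n$ nodes.

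\subsection{Closed walks}

For $j\ge j_0$ let $R_j=2(P_{j_0}+\cdots+P_j)$.
A node is {\bf $j$-clean} if every node within distance $R_j$ of it is regular
and belongs to no witness of level at most $j$.
The {\bf displacement} of a walk through regular nodes is the sum of the directions of its steps.

A forbidden word does not immediately give a witness, because the square needed for the computation
might wrap around and overlap itself.
The next lemma excludes this by induction on the level.

\begin{lemma}[Clean walks have divisible displacement]\label{lem:walks}
For $j\ge j_0$, every closed walk through $j$-clean nodes has displacement in $m_j\ZZ^2$.
\end{lemma}
\begin{proof}
Let $v$ be $j$-clean. As $R_j\ge2P_j$, the map $z\mapsto v+z$ is a chart on $[-P_j,P_j]^2$.
We claim that it is injective on $S=[0,P_j-1]^2$.
For $j=j_0$ this holds because $v$ is regular and $h=P_{j_0}$.
For $j>j_0$, each node $v+z$ with $z\in S$ is within distance $2P_j=R_j-R_{j-1}$ of $v$,
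and so is $(j-1)$-clean.
If $v+z=v+z'$ with $z,z'\in S$, then a lattice path from $z$ to $z'$ inside $S$ gives a closed walk
through $(j-1)$-clean nodes with displacement $z'-z$.
By induction $z'-z\in m_{j-1}\ZZ^2$.
Its coordinates are smaller than $P_j$ in absolute value, so \cref{eq:j0} gives $z=z'$.

It follows that neither of the words $a_i(v)\cdots a_i(v+\ell_je_i)$, $i=1,2$, is forbidden,
since otherwise $v$ would belong to a witness of level $j$.
Define $\Phi(v)\in(\ZZ/m_j)^2$ for $j$-clean $v$ by
\begin{align}\label{eq:Phi}
\Phi_i(v)=\phi_j\big(a_i(v)\,a_i(v+e_i)\cdots a_i(v+(\ell_j-1)e_i)\big).
\end{align}
Suppose that $v$ and $v+e_i$ are both $j$-clean.
Then $\Phi_i(v+e_i)=\Phi_i(v)+1$ because the word in direction $e_i$ is not forbidden.
The other coordinate of $\Phi$ is the same at the two nodes, because $a_{3-i}$ does not change in direction $e_i$.
Hence $\Phi(v+e_i)=\Phi(v)+e_i$, and summing along a closed walk proves the lemma.
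\end{proof}

From now on let $J$ be the least $j\ge j_0$ with $m_j>n$, and write {\bf clean} for $J$-clean.
Then $3^J=O(\log n)$, so $\ell_J=O(\log^2n)$, and both $P_J$ and $R_J$ are $\polylog n$.

\begin{corollary}[Clean nodes have planar coordinates]\label{cor:coords}
There is a map $\pi$ from the clean nodes to $\ZZ^2$ such that $\pi(v+d)=\pi(v)+d$
whenever $v$ and $v+d$ are clean.
\end{corollary}
\begin{proof}
A cycle in the subgraph induced by the clean nodes has at most $n<m_J$ edges.
By \cref{lem:walks} its displacement is zero.
Define $\pi$ by summing directions along a spanning forest of this subgraph.
Every other edge closes a cycle, so the relation holds on it too.
\end{proof}

The map $\pi$ is unique up to a translation on each component.
We do not claim that it can be computed locally.

\subsection{Repairing parities}

\begin{lemma}[Choosing witnesses]\label{lem:choose}
A deterministic algorithm with $T_0=\polylog n$ rounds tells each node whether it is clean,
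and chooses a family of pairwise disjoint witnesses with the following property.
Call a node {\bf free} if it is not regular or belongs to a chosen witness.
Then every node that is not clean is within distance $D=R_J+2P_J$ of a free node.
\end{lemma}
\begin{proof}
Cleanliness depends only on the input within distance $\polylog n$.
Form a graph whose vertices are the witnesses of level at most $J$, two being adjacent if they share a node.
A witness is determined by its level, its type, and its value at any one specified point of its square,
since its nodes are regular.
So a node belongs to at most $2\sum_{j\le J}P_j^2$ of these witnesses,
and the graph of witnesses has maximum degree $\Delta=\polylog n$.
Name each witness by its level, its type, and the identifier of $g(0)$.
Linial's algorithm~\cite{Linial} properly colors a graph of maximum degree $\Delta$, with names of
$O(\log n)$ bits, using $O(\Delta^2)$ colors in $O(\log^*n)$ rounds.
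Going through the color classes in order then gives a maximal independent set.
Each round is simulated in $O(P_J)$ rounds on $G$. We choose the witnesses in this set.

A node that is not clean is within distance $R_J$ of an irregular node
or of a witness of level at most $J$.
By maximality such a witness meets a chosen one, and any two of its nodes are within distance $2P_J$.
\end{proof}

\begin{lemma}[Errors can be moved to free nodes]\label{lem:repair}
Let $X$ be a set of edges, and call a node an {\bf error} if it is not free and has even degree in $X$.
Suppose that every error is within distance $k$ of a free node.
Then a valid output is given by a fixed rule, whose value at $v$ depends only on the input within
distance $T_0+2k+1$ of $v$ and on the edges of $X$ incident to nodes within distance $k$ of $v$.
\end{lemma}
\begin{proof}
Write the computations into the chosen witnesses and leave all other nodes blank.
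Then (C1) and (C2) hold, and the regular blank nodes are exactly those that are not free.
For each error take a shortest path to the set of free nodes, breaking ties by identifiers.
Let $F$ be the sum modulo $2$ of $X$ and all these paths.
A path changes the parity of the degree only at its two ends, one of which is its error and the other free.
Hence (C3) holds.
The paths have length at most $k$, which gives the stated dependence.
\end{proof}

\section{String Operators on a Product State}
\label{sec:strings}

Consider the square cellulation of a torus with $K\times K$ faces, $K\ge4$.
We write $p,q,r,s$ for vertices, $pq$ for an edge, and $pqrs$ for a face with its vertices in cyclic order.
Let
\begin{align}
\HH=\bigotimes_{p}\HH_p\otimes\bigotimes_{pq}\HH_{pq}\otimes\HH_{\rm rest},
\end{align}
and let $\Omega$ be a unit vector that is a product over these factors.
Suppose that for each edge we are given a self-adjoint unitary $A_{pq}=A_{qp}$ acting on
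$\HH_p\otimes\HH_{pq}\otimes\HH_q$, and that these operators commute.
Let $A_{\partial f}$ be their product around the face $f$.

If $\Omega$ is an exact eigenvector of every $A_{\partial f}$, the product of the eigenvalues is $1$,
since every edge lies in two faces.
We need the same conclusion for approximate eigenvectors.
Adding up the errors would require them to be of order $K^{-2}$, and our $K$ will be exponentially large.
The point of the following lemma is that a constant error suffices.

\begin{lemma}[Approximate charges sum to zero]\label{lem:strings}
There is an absolute constant $\epsilon_0\in(0,1)$ with the following property.
If signs $b_f=\pm1$ satisfy $\|A_{\partial f}\Omega-b_f\Omega\|\le\epsilon_0$ for every face $f$,
then $\prod_f b_f=1$.
\end{lemma}
\begin{proof}
Let $\epsilon>0$ bound all the errors, and suppose that it is small.
For vectors or numbers, write $x\approx y$ if $\|x-y\|\le C\epsilon$ with an absolute constant $C$.
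Each such relation below is derived in a bounded number of steps from a bounded number of faces,
so the constants do not depend on $K$ or on any dimension.

Let $u$ be a unit vector in one tensor factor, and let $Q_u$ be the projection onto $u$ in that factor.
Say that a unit vector $x\in\HH$ is \emph{near $u$} at that factor if $Q_ux\approx x$.
We use three facts.
\begin{enumerate}
\item[(F1)] Being near $u$ is preserved by a unitary acting on the other factors,
and by replacing $x$ with $x'\approx x$.
\item[(F2)] If $x$ is near both $u$ and $u'$ at the same factor, then $Q_u\approx Q_{u'}$ in operator norm.
Indeed, $Q_ux=u\otimes y$ with $\|y\|\approx1$, and $(1-Q_{u'})(u\otimes y)\approx0$,
so $(1-Q_{u'})u\approx0$.
\item[(F3)] If $x$ is near given vectors at a bounded number of factors, and agrees exactly with $\Omega$
on the other factors, then $x$ is $\approx$ a phase times the corresponding product vector.
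This follows by applying the projections one after another.
\end{enumerate}
The operators commute and square to one, so for a face $f=pqrs$ the hypothesis gives
\begin{align}
A_{pq}A_{rs}\Omega&\approx b_f\,A_{qr}A_{sp}\Omega, \label{eq:opp}\\
A_{qr}A_{pq}\Omega&\approx b_f\,A_{sr}A_{ps}\Omega. \label{eq:adj}
\end{align}

We first show that a string only changes the state at its two ends.
Put $\xi=A_{pq}A_{rs}\Omega$ and $\eta=A_{qr}A_{sp}\Omega$.
In each of these vectors, the two operators act on disjoint factors of a product state.
So on $\HH_p\otimes\HH_{pq}\otimes\HH_q$ the reduced state of $\xi$ is a pure state $\alpha$,
while that of $\eta$ is a product $\rho_p\otimes\ket{\Omega_{pq}}\!\bra{\Omega_{pq}}\otimes\rho_q$.
Since $\|\xi-b_f\eta\|\le\epsilon$, the expectation of the latter state in $\alpha$ is at least $1-\epsilon^2$.
Hence $\rho_p$ has an eigenvector $u$ with eigenvalue at least $1-\epsilon^2$,
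which means that $\eta$ is near $u$ at $\HH_p$.
By \cref{eq:opp} so is $\xi$, and by (F1) so are both $A_{pq}\Omega$ and $A_{sp}\Omega$.
Apply this to the four faces at $p$ and use (F2).
We obtain one unit vector $u_p\in\HH_p$ such that $A_{pq}\Omega$ is near $u_p$ for all four neighbors $q$ of $p$.
Also, $\eta$ agrees with $\Omega$ on $\HH_{pq}$, so $\xi$ and $A_{pq}\Omega$ are near $\Omega_{pq}$ there.

Let $\ket p$ be the vector obtained from $\Omega$ by replacing $\Omega_p$ with $u_p$,
and let $\ket{p,q}$ be obtained by making this replacement at two distinct vertices.
By (F3) there are phases $\theta_{pq}=\theta_{qp}$ with
\begin{align}\label{eq:create}
A_{pq}\Omega\approx\theta_{pq}\ket{p,q}.
\end{align}

Next we show that a string moves an end from one vertex to the next.
Given an oriented edge from $q$ to $r$, choose a face $pqrs$ containing it, and let $x=A_{qr}A_{pq}\Omega$.
By (F1), $x$ is near $u_p$ at $\HH_p$. Since the two operators commute, it is also near $u_r$ at $\HH_r$.
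By \cref{eq:adj} it is near the components of $\Omega$ at $\HH_q$, $\HH_{pq}$ and $\HH_{qr}$,
because the operators on the right side do not act there.
So by (F3) and \cref{eq:create}, $A_{qr}\ket{p,q}$ is $\approx$ a phase times $\ket{p,r}$.
As $A_{qr}$ does not act on $\HH_p$, we may replace $u_p$ by $\Omega_p$ on both sides.
This gives a phase $\kappa_{qr}$, depending on the oriented edge, with
\begin{align}\label{eq:hop}
A_{qr}\ket q\approx\kappa_{qr}\ket r .
\end{align}
Reversing the last replacement, we find for any two distinct neighbors $p,r$ of $q$ that
\begin{align}\label{eq:two}
A_{qr}A_{pq}\Omega\approx\theta_{pq}\kappa_{qr}\ket{p,r}.
\end{align}

Finally, we normalize the phases so that they become signs.
Since $A_{qr}^2=1$, \cref{eq:hop} gives $\kappa_{qr}\kappa_{rq}\approx1$.
Since $A_{pq}$ and $A_{qr}$ commute, \cref{eq:two} gives $\theta_{pq}\kappa_{qr}\approx\theta_{qr}\kappa_{qp}$.
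Thus the four ratios $\kappa_{qr}/\theta_{qr}$ at a vertex $q$ are approximately equal.
Let $c_q$ be a square root of one of them, so that $\kappa_{qr}\approx c_q^2\theta_{qr}$ for each neighbor $r$.
Put $\tau_{qr}=c_qc_r\theta_{qr}=\tau_{rq}$. Then
\begin{align}
\tau_{qr}^2\approx\kappa_{qr}\kappa_{rq}\approx1 ,
\end{align}
so $\tau_{qr}\approx\sigma_{qr}$ for a sign $\sigma_{qr}=\sigma_{rq}$.
Substituting \cref{eq:two} into both sides of \cref{eq:adj} gives
$\theta_{pq}\theta_{qr}c_q^2\approx b_f\,\theta_{ps}\theta_{sr}c_s^2$.
Multiplying by $c_pc_r$, we obtain
\begin{align}
\sigma_{pq}\sigma_{qr}\approx b_f\,\sigma_{ps}\sigma_{sr}.
\end{align}
Both sides are signs, so they are equal once $\epsilon$ is below an absolute constant.
Hence $b_f$ is exactly the product of $\sigma$ around $f$.
Every edge lies in two faces, and therefore $\prod_fb_f=1$.
\end{proof}

\section{Locality of the Odd Subgraph Problem}
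\label{sec:main}

\subsection{With Bounded Dependence}

\begin{theorem}\label{thm:bd}
The problem $\Pi$ has a bounded-dependence outcome of locality $\polylog n$
whose output is valid with probability one on every input.
\end{theorem}
\begin{proof}
Fix a map $\pi$ as in \cref{cor:coords}, and let $\lambda(v)$ be independent uniform bits on the clean nodes.
Call a node \emph{inner} if it and its four neighbors are clean.
For inner $v$ and $i=1,2$, put the edge $\{v,v+e_i\}$ in $X$ when $X_i(v)=1$, where modulo $2$
\begin{align}\label{eq:X}
X_1(v)=\lambda(v)+\lambda(v-e_2)+\pi_1(v),\qquad
X_2(v)=\lambda(v)+\lambda(v-e_1).
\end{align}
No other edge belongs to $X$.

If all nodes within distance two of $v$ are clean, then $v$, $v-e_1$ and $v-e_2$ are inner.
The degree of $v$ in $X$ is then, modulo $2$,
\begin{align}
X_1(v)+X_1(v-e_1)+X_2(v)+X_2(v-e_2)=\pi_1(v)+\pi_1(v-e_1)=1,
\end{align}
since each of the bits $\lambda(v)$, $\lambda(v-e_1)$, $\lambda(v-e_2)$, $\lambda(v-e_1-e_2)$ occurs twice.
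So by \cref{lem:choose} every error is within distance $k=D+2$ of a free node.
We apply \cref{lem:repair} to obtain the output, which is always valid.

We check the two conditions of \cref{sec:models} with $T=T_0+2k+2=\polylog n$.
Let $A$ be a set of nodes, and let $U$ be the set of clean nodes within distance $k+2$ of $A$.
The radius-$T$ view of $A$ determines $U$, and it determines which nodes within distance $k+1$ of $A$ are inner.
The output on $A$ is a fixed function of this view and of the values $X_i(v)$ at those inner nodes.
These values involve $\lambda$ and $\pi$ only on $U$.
Since $\pi$ is not random and the bits $\lambda$ are independent, condition (ii) follows.

For condition (i), suppose that a second $n$-node input contains the same view of $A$,
and let $\pi'$ be its coordinate map.
Both $\pi$ and $\pi'$ increase by $d$ along any step $d$ within $U$.
So $c=\pi'_1-\pi_1$ is constant on each component of the subgraph induced by $U$.
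Define bits on $U$ by
\begin{align}
\lambda'(u)=\lambda(u)+c(u)\,\pi_2(u) \bmod 2 .
\end{align}
They are again independent and uniform.
Now replace $(\lambda,\pi)$ by $(\lambda',\pi')$ in \cref{eq:X}.
The sum $\lambda(v)+\lambda(v-e_2)$ changes by $c(v)$, and so does $\pi_1(v)$, so $X_1(v)$ is unchanged.
The value $X_2(v)$ is unchanged because $\pi_2(v)=\pi_2(v-e_1)$.
Thus the outputs on $A$ in the two inputs can be coupled to be equal.
\end{proof}

\subsection{With Quantum or Classical Communication}

\begin{theorem}\label{thm:quantum}
There are absolute constants $C$ and $\gamma>0$ with the following property.
For every $n$, every $T\ge1$, and every $T$-round quantum-LOCAL algorithm,
there is a connected $n$-node input on which the algorithm solves $\Pi$ with probability at most
$\exp\big(-\gamma\lfloor n/(CT^2)\rfloor\big)$.
\end{theorem}
\begin{proof}
Let $L$ be the least power of $3$ that exceeds both $2T+2$ and $h$.
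Put $w=3L$, $M=3^w$, and $k=\lfloor n/w^2\rfloor$.
Then $w^2\le CT^2$ for an absolute constant $C$, and $w$ divides $M$.
We may assume that $k\ge1$.

Fix $\nu\in\{0,\ldots,k-1\}$.
Consider the grid $(\ZZ/M)^2$ with its natural directions, with letters $a_i(z)=\bar\omega(z_i)$,
and with identifiers
\begin{align}
1+\nu w^2+(z_1\bmod w)+w\,(z_2\bmod w).
\end{align}
These identifiers are at most $n$, and they are distinct within any $w\times w$ square.
Run the program of the algorithm, with the parameter $n$, at every node of this torus.%
\footnote{The torus is not a legal $n$-node input, and we assume nothing about correctness on it.
If the model has port numbers, we assign them according to the directions.}
We obtain a product vector $\Omega$ and commuting measurements as in \cref{sec:models}.

Divide the torus into cells of $L\times L$ nodes, by lines at half-integer coordinates.
This is a square cellulation with $K=M/L$, which is odd and larger than $4$.
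Say that a grid edge is \emph{marked} if its half-edge with direction $e_1$ or $e_2$ has output bit $1$.
For a side $pq$ of a cell, let $A_{pq}$ be the observable $(-1)^N$,
where $N$ is the number of marked edges crossing $pq$.
These are commuting self-adjoint unitaries, and $A_{pq}$ acts on the nodes within $\ell^\infty$ distance
$T+1$ of the segment $pq$.

Let $\HH_p$ consist of the nodes within $\ell^\infty$ distance $T+1$ of the corner $p$,
and let $\HH_{pq}$ consist of the remaining nodes within that distance of $pq$.
A node that is this close to two sides meeting at $p$ belongs to $\HH_p$.
Together with $L>2T+2$, this shows that the factors are disjoint
and that $A_{pq}$ acts on $\HH_p\otimes\HH_{pq}\otimes\HH_q$.
We apply \cref{lem:strings} with all $b_f=-1$.
The number of cells is odd, so some cell $f$ has $\|A_{\partial f}\Omega+\Omega\|>\epsilon_0$.
Equivalently, the event $E_\nu$ that an even number of marked edges cross the boundary of $f$ has probability
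\begin{align}
\tfrac14\|A_{\partial f}\Omega+\Omega\|^2>\tfrac14\epsilon_0^2 .
\end{align}
The cell $f$ and the eight cells around it form a block, which we cut out together with its identifiers.

Do this for each $\nu$.
Join the $k$ blocks in a chain by single edges between corners, and attach a path containing the remaining
$n-kw^2$ nodes to a corner, using the unused identifiers in $\{1,\ldots,n\}$ and arbitrary labels.
The result is a legal connected input.
The event $E_\nu$ is determined by nodes whose radius-$T$ neighborhoods avoid the boundary of the $\nu$th block.
So in this input the events $E_\nu$ have the same probabilities as on the tori, and they are independent.

In a valid output all nodes are blank, by \cref{lem:sound}.
The nodes of each central cell are regular, since $L>h$.
By (C3), each of these $L^2$ nodes has odd degree in $F$.
As $L^2$ is odd, an odd number of edges of $F$ leave the cell.
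Hence none of the events $E_\nu$ occurs, and the success probability is at most
$(1-\epsilon_0^2/4)^k\le\exp(-\epsilon_0^2k/4)$.
\end{proof}

\begin{corollary}\label{cor:main}
The problem $\Pi$ has locality $\polylog n$ in the bounded-dependence model,
and round complexity $\Theta(\sqrt n)$ in the deterministic LOCAL, randomized LOCAL, and quantum-LOCAL models.
The lower bound holds for every fixed positive success probability.
\end{corollary}
\begin{proof}
The first statement is \cref{thm:bd}, and the lower bound follows from \cref{thm:quantum}.
It remains to give a deterministic algorithm.
Let $k=\lceil\sqrt n\rceil$.
If all nodes within distance $k$ of some node were clean, then the map $\pi$ of \cref{cor:coords}
would take at least $2k^2+2k+1>n$ values, which is impossible.
So by \cref{lem:choose} every node is within distance $k+D$ of a free node.
Applying \cref{lem:repair} with $X=\emptyset$ solves $\Pi$ in $O(\sqrt n)$ rounds.
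\end{proof}

This gap cannot be improved by more than a polylogarithmic factor.
By Theorem~1.2 of Ref.~\cite{Balliu}, in the form given there for bounded-dependence outcomes,
every LCL that is solved with high probability by an outcome of locality $T(n)$
has a randomized LOCAL algorithm with $O(\sqrt{nT(n)}\polylog n)$ rounds.
Thus, among LCLs of polylogarithmic bounded-dependence locality,
the largest possible exponent of $n$ in the round complexity is exactly $1/2$,
for both classical and quantum algorithms.

\begin{remark}
The absence of shared resources is essential in \cref{thm:quantum}.
Suppose that the nodes share randomness, and choose $J$ so that $m_J>n^2$.
Let $c\in\ZZ/m_J$ be uniform and shared.
For inner $v$, put $\{v,v+e_1\}$ in $X$ when the representative of $\Phi_1(v)+c$ in $\{0,\ldots,m_J-1\}$ is odd,
where $\Phi$ is given by \cref{eq:Phi} with $j=J$.
With probability at least $1-1/n$, no clean node has $\Phi_1(v)+c=0$.
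In that case every error is within distance $D+2$ of a free node,
and \cref{lem:repair} solves $\Pi$ in $\polylog n$ classical rounds.
The content of \cref{thm:bd} is that the long-range correlations created by such a shared choice
can be hidden completely, even though no fast quantum algorithm can produce the result.
\end{remark}

\end{document}
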